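# Extreme heights and scaling limits of heavy-tailed gradient surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient random surfaces on $\mathbb Z^d$ are expected to converge to the Gaussian free field under an integrability condition that has not been identified. We find this condition for edge weights that are Gaussian scale mixtures decaying like $|t|^{-\beta}$, and we find the limit when it fails. Conditioning lightens the tail of such a mixture. From this we prove that, for every $\beta>1/d$, the heights have tail exponent $\alpha=2d\beta-1$ and their extremes converge to a Poisson process. The rescaled surface converges to the Gaussian free field if $\alpha>2d/(d+2)$, even when its variance is infinite. It converges to $\alpha$-stable white noise if $\alpha<2d/(d+2)$, and to an independent sum of the two at the threshold. The Student potential is treated as an example.

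**Keywords:** *Extreme value theory; Gaussian free field; Gaussian scale mixtures; Gradient surfaces; Heavy-tailed distributions; Stable laws.*

## 1. Introduction

Interfaces in statistical mechanics are commonly modelled by gradient surfaces. Given $d\ge2$, a finite set $\Lambda\subset\mathbb Z^d$ and an even potential $U$, such a surface is a random function $\phi$ that vanishes outside $\Lambda$ and has law
$$
\mathbb P_\Lambda(d\phi)=\frac1{Z_\Lambda}\prod_{e\in E(\Lambda)}w(\nabla\phi(e))\prod_{x\in\Lambda}d\phi_x,\qquad w=e^{-U}, \tag{1.1}
$$
where $E(\Lambda)$ is the set of edges meeting $\Lambda$. Brascamp et al. (1975) conjectured that the fluctuations stay bounded for $d\ge3$ when all powers of $w$ are integrable. It is also predicted that, under a mild integrability condition, the surface converges to the Gaussian free field (GFF), as a random walk converges to Brownian motion (see Magazinov and Peled, 2022, Section 1.3). For walks, both the condition and the alternative limits are classical. For surfaces, to our knowledge, neither was known.

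The Gaussian limit was proved for uniformly convex potentials by Naddaf and Spencer (1997) and Miller (2011). Biskup and Kotecký (2007) introduced weights that are mixtures of Gaussian functions, and Biskup and Spohn (2011) obtained the GFF when the mixing measure has compact support in $(0,\infty)$. Ye (2019) treated some subquadratic potentials, and Buchholz et al. (2026) a broad non-convex class. All these potentials grow at least like a power of $|t|$.

Integrability becomes an issue for logarithmic potentials, where the closest result is due to Sellke (2024). For $d\ge3$ and $U'(t)\ge\min(\varepsilon t,\beta/t)$, he proves tightness of the heights if $\beta>1$, and a tail bound with exponent $2d(\beta-1)$ if $\beta>3$. He also asks whether the largest fluctuations occur in both directions.

Our starting point comes from risk theory. Usseglio-Carleve (2018, Proposition 2.2 and Lemma 5.1) considers a Gaussian vector multiplied by a heavy-tailed scale. He shows that conditioning on $n$ components raises the tail exponent of the remaining one by $n$, with a constant inversely proportional to the density of the conditioning values. The gradients in (1.1) are, formally, independent variables conditioned to sum to zero around every cycle. A spike makes $2d$ of them large, each with exponent $\beta-1$, under $2d-1$ linear constraints. This suggests the exponent
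$$
\alpha=2d(\beta-1)+(2d-1)=2d\beta-1, \tag{1.2}
$$
which makes sense even when $w$ is not integrable.

We prove a version of this shift that is uniform in $\Lambda$, and use it to determine the tails, the extremes and the scaling limit for all $\beta>1/d$. In a box of side $N$, spikes contribute $N^{d/\alpha}$ to a linear statistic and the bulk contributes $N^{1+d/2}$. The limit therefore changes at
$$
\alpha_c=\frac{2d}{d+2},\qquad\text{that is, at}\quad\beta_c=\frac1{2d}+\frac1{d+2}.
$$
A related competition between single-site traps and homogenization is known for the spectrum of independent random conductances (Flegel et al., 2019).

Section 2 sets out the mixture representation and the shift of exponents. Section 3 computes the tail of a height, and Section 4 deals with the extremes and with Sellke's question. The scaling limits are given in Section 5, and the Student potential is discussed in Section 6. Proofs are in the Appendix.

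## 2. Preliminaries

We write $\Lambda_N=\{1,\dots,N-1\}^d$, $\Omega=(0,1)^d$ and $Q(x,n)=\{y\in\mathbb Z^d:|y-x|_\infty\le n\}$. Constants $c,C>0$ never depend on $\Lambda$, $N$ or $x$. Unless stated otherwise, the following assumption is in force.

**Assumption 1** (Gaussian mixture with a power tail). *There are a probability measure $\rho$ on $(0,\infty)$ with finite mean, $\lambda>0$ and $\beta>1/d$ such that*
$$
w(t)=\int e^{-\kappa t^2/2}\rho(d\kappa),\qquad w(t)\underset{|t|\to\infty}{\sim}\lambda|t|^{-\beta}. \tag{2.1}
$$

Thus $\alpha>1$. The next lemma explains the restriction on $\beta$.

**Lemma 2.1** (Existence of the surface). *Let (2.1) hold with some $\beta>0$. If $\beta\ge1/d$, then $Z_\Lambda<\infty$ for every $\Lambda$. If $\beta<1/d$, then $Z_{\Lambda_N}=\infty$ for large $N$.*

Following Biskup and Kotecký (2007), we give each edge of $\mathbb Z^d$ a conductance $\kappa_e$ and extend $\mathbb P_\Lambda$ to the law proportional to
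$$
e^{-\mathcal E_\kappa(\phi)/2}\,d\phi\prod_e\rho(d\kappa_e),\qquad \mathcal E_\kappa(u)=\sum_e\kappa_e(\nabla u(e))^2 .
$$
Let $D_\Lambda(\kappa)$ be the determinant of $\mathcal E_\kappa$ on $\mathbb R^\Lambda$. The law $\nu_\Lambda$ of $\kappa$ has density proportional to $D_\Lambda^{-1/2}$ with respect to the product measure. Given $\kappa$, the field is centered Gaussian, and for any linear form $\Phi$,
$$
\operatorname{Var}(\Phi(\phi)\mid\kappa)=\max_{u\in\mathbb R^\Lambda}\{2\Phi(u)-\mathcal E_\kappa(u)\}=\max_{u\ne0}\frac{\Phi(u)^2}{\mathcal E_\kappa(u)}. \tag{2.2}
$$
Define the edge scales, vertex scales and local averages by
$$
a_e=\kappa_e^{-1/2},\qquad \xi_x=\Big(\sum_{y\sim x}\kappa_{xy}\Big)^{-1/2},\qquad \bar u_x=\xi_x^2\sum_{y\sim x}\kappa_{xy}u_y .
$$
The conditional covariance is the inverse of $\mathcal E_\kappa$. Hence, for $x\in\Lambda$,
$$
\operatorname{Cov}(\phi_x-\bar\phi_x,\phi_y\mid\kappa)=\xi_x^2\mathbf 1_{x=y},\qquad \phi_x=\bar\phi_x+\xi_xG_x. \tag{2.3}
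$$
Given $\kappa$, the $G_x$ are standard Gaussian, and they are independent on any set without adjacent vertices.

Let $B$ be a cube and $S$ the set of edges with both ends in $B$. For $T\subset S$, let $k(T)+1$ be the number of components of $(B,S\setminus T)$, and put
$$
\operatorname{cost}(T)=\beta|T|-k(T)=(\beta-1)|T|+\big(|T|-k(T)\big).
$$
The last bracket is the number of independent cycles left after contracting $S\setminus T$. As in (1.2), each constraint adds one to the exponent.

**Lemma 2.2** (Shift of the exponents). *Let $T(t)=\{e\in S:a_e>t\}$. For every sequence $T_0\supset T_1\supset\cdots$ that is eventually empty,*
$$
\mathbb P_\Lambda\big(T(2^m)=T_m\text{ for all }m\ge0\ \big|\ \kappa_e,\ e\notin S\big)\le C\,2^{-\sum_m\operatorname{cost}(T_m)},
$$
*where $C$ depends on $B$ only through its size.*

The proof orders the scales as in power counting for Feynman integrals (Hepp, 1966). Now take $B=Q(x,r)$. We call $T$ *separating* if two vertices of $Q(x,2)$ lie in different components of $(B,S\setminus T)$. We call it a *star* if it consists of the $2d$ edges at one vertex. A star has cost $\alpha$.

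**Lemma 2.3** (Cheapest cuts). *There are $r\ge3$ and $\delta>0$ such that:*

*(i) every non-empty $T$ has cost at least $\delta$;*

*(ii) every separating $T$ other than a star has cost at least $\alpha+\delta$.*

We fix $r$ and $\delta$, and set $\alpha'=\alpha+\delta/2$. The next statement uses the FKG property of the conductances, observed by Buchholz (2021).

**Proposition 2.4** (Limiting conductances). *The laws $\nu_\Lambda$ decrease stochastically with $\Lambda$. As $\Lambda\uparrow\mathbb Z^d$, they converge weakly to a law $\nu$ on positive conductances. This law is invariant under the lattice symmetries and ergodic under translations.*

By Strassen's theorem, we may work on one probability space carrying $\omega\sim\nu$ and, for each $\Lambda$, conductances $\kappa\sim\nu_\Lambda$ with $\omega\le\kappa$.

## 3. Extremal coefficients

We show that the tail of $\phi_x$ comes entirely from the term $\xi_xG_x$ in (2.3).

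### 3.1. The exponent $\alpha$

Let $S_x$ and $T_x(t)$ denote $S$ and $T(t)$ for the cube $Q(x,r)$. Define
$$
s_x=\sup\{t:T_x(t)\text{ is separating}\},\qquad s'_x=\sup\{t:T_x(t)\text{ is separating and not a star}\}.
$$
Put $\|u\|_x^2=\sum_{e\in S_x}\kappa_e(\nabla u(e))^2$, so that $\sum_x\|u\|_x^2\le C\mathcal E_\kappa(u)$.

**Lemma 3.1** (Local scales). *For all $x\in\mathbb Z^d$ and $t>0$,*
$$
\mathbb P_\Lambda(s_x>t\mid\kappa_e,\ e\notin S_x)\le Ct^{-\alpha},\qquad \mathbb P_\Lambda(s'_x>t)\le Ct^{-\alpha'}. \tag{3.1}
$$
*For $y\sim x$ we have $\xi_x\le s_x$ and $\xi_x\wedge\xi_y\le s'_x$. Moreover, every function $u$ satisfies*
$$
|u_x-\bar u_x|\le\xi_x\|u\|_x,\qquad |u_x-u_y|\le Cs_x\|u\|_x,\qquad|\bar u_x-\bar u_y|\le Cs'_x\|u\|_x. \tag{3.2}
$$

Large scales can be bypassed by percolation, a usual device for random conductances (see Mathieu, 2008).

**Lemma 3.2** (Detours). *There are $\kappa$-measurable cubes $Q_x=Q(x,R_x)$ and points $\tilde x\in Q_x$, with $\mathbb P_\Lambda(R_x>n)\le Ce^{-cn}$, such that $\tilde u_x:=u_{\tilde x}$ satisfies, for every $u$ and $y\sim x$,*
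$$
|\tilde u_x-\tilde u_y|\le C\sum_{z\in Q_x}\|u\|_z,\qquad |\bar u_x-\tilde u_x|\le C\sum_{z\in Q_x}(1+s'_z)\|u\|_z. \tag{3.3}
$$

By Minkowski's inequality, each moment of $\mu_z=\#\{x:z\in Q_x\}$ is bounded uniformly in $z$ and $\Lambda$.

**Proposition 3.3** (Lighter tail of the local average). *Let $1\le p<\alpha'$ and $\bar\sigma_x^2=\operatorname{Var}(\bar\phi_x\mid\kappa)$, $x\in\Lambda$. If $d\ge3$, then $\mathbb E_\Lambda\bar\sigma_x^p\le C$. If $d=2$ and $\Lambda=\Lambda_N$, there are $\kappa$-measurable events $\mathcal A_N$, of probability tending to one, with $\mathbb E[\bar\sigma_x^p;\mathcal A_N]\le C(\ln N)^{p/2}$ for all $x\in\Lambda_N$.*

### 3.2. The constant $\ell$

For $x\in\Lambda$, let $\mathcal F_x=\sigma(\kappa_e:e\not\ni x)$. Let $\hat{\mathbb E}$ be the expectation for the Gaussian field $\psi$ on $\Lambda\setminus\{x\}$ that vanishes outside $\Lambda$ and has energy $\sum_{e\not\ni x}\kappa_e(\nabla\psi(e))^2$. The counterpart of the reciprocal density of Usseglio-Carleve (2018) is
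$$
\gamma_x^\Lambda(\kappa)=\Big(\hat{\mathbb E}\int_{\mathbb R}\prod_{y\sim x}w(s-\psi_y)\,ds\Big)^{-1}.
$$
With $G$ standard Gaussian, set
$$
\gamma_x=\sup_{\Lambda\ni x}\gamma^\Lambda_x(\omega),\qquad \ell=\frac{\lambda^{2d}}{\alpha}\,\mathbb E\gamma_0,\qquad c_0=\frac{\lambda^{2d}}{\alpha\,\mathbb EG_+^\alpha},\qquad \ell_0=c_0\,\mathbb E\gamma_0 .
$$

**Proposition 3.4** (Conditional tail of a scale). *We have $0<\ell<\infty$ and $t^\alpha\mathbb P_\Lambda(\xi_x>t\mid\mathcal F_x)\le C\gamma_x$. As $t$ and $\operatorname{dist}(x,\Lambda^c)$ tend to infinity,*
$$
\mathbb E\big|t^\alpha\mathbb P_\Lambda(\xi_x>t\mid\mathcal F_x)-c_0\gamma_x\big|\to0 .
$$

**Theorem 3.5** (Tail of the heights). *Let $d\ge3$. Then $\mathbb P_\Lambda(|\phi_x|>t)\le Ct^{-\alpha}$ for all $\Lambda$, $x$ and $t>0$. As $\Lambda\uparrow\mathbb Z^d$, the law of $\phi$ converges to a translation invariant law $\mathbb P_\infty$, and*
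$$
\mathbb P_\infty(\phi_0>t)\underset{t\to\infty}{\sim}\ell\,t^{-(2d\beta-1)}.
$$

## 4. Extreme heights

We return to $d\ge2$, take $\Lambda=\Lambda_N$ and put $b_N=N^{d/\alpha}$. Point processes converge in law on sets where the second coordinate is bounded away from zero.

**Proposition 4.1** (Extreme scales). *The process $\sum_{x\in\Lambda_N}\delta_{(x/N,\,\xi_x/b_N)}$ converges to a Poisson process on $\overline\Omega\times(0,\infty)$ with intensity $dy\otimes\ell_0\alpha t^{-\alpha-1}dt$.*

**Theorem 4.2** (Extreme heights). *The process $\sum_{x\in\Lambda_N}\delta_{(x/N,\,\phi_x/b_N)}$ converges to a Poisson process on $\overline\Omega\times(\mathbb R\setminus\{0\})$ with intensity $dy\otimes\ell\alpha|s|^{-\alpha-1}ds$. In particular, for $s,t>0$,*
$$
\mathbb P_{\Lambda_N}\big(\max\phi\le sb_N,\ \min\phi\ge-tb_N\big)\to\exp(-\ell s^{-\alpha}-\ell t^{-\alpha}).
$$

The orders of magnitude do not require $w$ to be a mixture.

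**Proposition 4.3** (Beyond mixtures). *Let $d\ge3$, $\beta>1/d$ and $\varepsilon>0$. In place of Assumption 1, let $U:\mathbb R\to\mathbb R$ be even and non-decreasing on $[0,\infty)$, with $U'(t)\ge\min(\varepsilon t,\beta/t)$ for almost every $t>0$. Then $\mathbb P_\Lambda(|\phi_x|>t)\le Ct^{-\alpha}$. If also $U(t)\le\beta\ln(1+|t|)+C$, then*
$$
\lim_{s\to0}\ \liminf_{|\Lambda|\to\infty}\ \mathbb P_\Lambda\big(s\le|\Lambda|^{-1/\alpha}\max\phi\le1/s\big)=1,
$$
*and the same holds for $-\min\phi$.*

This answers Sellke's question for power tails on $\mathbb Z^d$: the largest fluctuations occur in both directions. It also corrects the lower bound with exponent $2d(\beta-1)$, and the resulting order of the maximum, stated in the arXiv version of Sellke (2024). The missing shift is already visible for $\Lambda=\{0\}$, where the density is proportional to $w^{2d}$.

## 5. Scaling limits

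Let $f$ be continuous on $\overline\Omega$, and put
$$
f_x=f(x/N)\mathbf 1_{x\in\Lambda_N},\qquad \|f\|_{-1}^2=\sup_{\zeta\in H^1_0(\Omega)}\Big\{2\int f\zeta-\int|\nabla\zeta|^2\Big\}.
$$
The latter is the variance of the Dirichlet GFF tested against $f$. We first study $W_N=\operatorname{Var}(\sum_xf_x\bar\phi_x\mid\kappa)$.

**Proposition 5.1** (Contribution of the bulk). *If $\alpha<\alpha_c$, then $W_N/b_N^2\to0$ in probability. If $\alpha\ge\alpha_c$, there is a constant $\bar\kappa\in(0,\infty)$, depending only on $d$ and $U$, such that $N^{-d-2}W_N\to\|f\|_{-1}^2/\bar\kappa$ in probability.*

Adding the spikes gives the main result. For $\alpha<2$, let $c_\alpha=\ell\alpha\int_{\mathbb R}(1-\cos s)|s|^{-\alpha-1}ds$.

**Theorem 5.2** (Scaling limits). *Let $d\ge2$ and $\bar b_N=\max(N^{d/\alpha},N^{1+d/2})$. Under Assumption 1,*
$$
\lim_{N\to\infty}\mathbb E_{\Lambda_N}\exp\Big(\frac i{\bar b_N}\sum_xf_x\phi_x\Big)=
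\begin{cases}
\exp\big(-c_\alpha\int|f|^\alpha\big), & \alpha<\alpha_c,\\[1mm]
\exp\big(-c_\alpha\int|f|^\alpha-\frac1{2\bar\kappa}\|f\|_{-1}^2\big), & \alpha=\alpha_c,\\[1mm]
\exp\big(-\frac1{2\bar\kappa}\|f\|_{-1}^2\big), & \alpha>\alpha_c.
\end{cases}
$$

The three limits are symmetric $\alpha$-stable white noise, its independent sum with a GFF, and a GFF. By linearity, the convergence holds jointly for finitely many test functions. For $d=2$ only the third case occurs, while for $d\ge3$ all three do.

## 6. Example: the Student potential

The potential $U(t)=\frac\beta2\ln(1+t^2)$ satisfies (2.1) with $\lambda=1$, where $\rho$ is the $\chi^2$ law with $\beta$ degrees of freedom. It shows that the condition $\beta>1/d$ cannot be relaxed to $\beta\ge1/d$.

**Proposition 6.1** (The borderline case). *For the Student potential with $\beta=1/d$, the average of $\mathbb E_{\Lambda_N}[(1+\nabla\phi(e)^2)^{-1}]$ over $e\in E(\Lambda_N)$ equals $1/N$. Hence the gradient on a uniformly chosen edge diverges in probability.*

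| Range of $\beta$ | Surface | Scaling limit |
|---|---|---|
| $\beta<1/d$ | undefined on large boxes | none |
| $\beta=1/d$ | gradients diverge | not determined here |
| $1/d<\beta<\beta_c$ | tight, infinite variance | stable white noise |
| $\beta=\beta_c$ | tight, infinite variance | stable white noise plus GFF |
| $\beta_c<\beta\le3/(2d)$ | tight, infinite variance | GFF |
| $\beta>3/(2d)$ | bounded variance | GFF |

*Table 1. The Student surface for $d\ge3$. In dimension three, $\beta_c=11/30$.*

For the Cauchy weight in the plane, $d=\beta=2$, we get $\alpha=7$. The surface converges to a GFF, but its maximum has order $N^{2/7}$ instead of the order $\ln N$ of the discrete GFF.

## 7. Conclusion

The shift of tail exponents under conditioning survives the infinitely many constraints of a gradient surface. For Gaussian mixtures with power tails, it determines the tail of a height, the law of the extremes and the exact range of Gaussian universality. The relevant moment of a height has order $2d/(d+2)$ rather than two.

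Some questions remain. The limit theorems use the mixture structure through the FKG inequality, and outside this class we only obtain Proposition 4.3. We have not treated tilted boundary conditions, nor the scaling limit at $\beta=1/d$.

## Appendix

### Proof of Lemma 2.1

Apply Hölder's inequality to the $d$ groups of parallel edges. It suffices to bound the partition function of a segment with $n$ free vertices, pinned ends and weight $v=w^d$. By Young's inequality this is $v^{*(n+1)}(0)\le\|v\|_{1+1/n}^{n+1}$, which is finite if $d\beta\ge1$.

Conversely, $Z_\Lambda\ge s^{|\Lambda|}w(s)^{|E(\Lambda)|}$ for every $s>0$. If $d\beta<1$, then $|\Lambda_N|>\beta|E(\Lambda_N)|$ for large $N$, and we let $s\to\infty$. $\Box$

### Proof of Lemma 2.2

By (2.1), $\rho((0,1])>0$ and $\rho((0,t^{-2}])\le e^{1/2}w(t)\le Ct^{-\beta}$. Let $\kappa^1$ and $\kappa^-$ be obtained from $\kappa$ by replacing $\kappa_e$, for $e\in S$, with $1$ and $\kappa_e\wedge1$ respectively. The function $Z(\kappa)=\int e^{-\mathcal E_\kappa(\phi)/2}d\phi$ is non-increasing. Hence the conditional density of $(\kappa_e)_{e\in S}$ with respect to $\rho^{\otimes S}$ is at most
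$$
\rho((0,1])^{-|S|}\frac{Z(\kappa^-)}{Z(\kappa^1)}\le C\Big(\frac{D_\Lambda(\kappa^1)}{D_\Lambda(\kappa^-)}\Big)^{1/2}. \tag{A.1}
$$

Let $Y$ be a minimal spanning tree of $(B,S)$ for the weights $a_e$. Let $\kappa^Y$ equal $1$ on $Y$, $0$ on $S\setminus Y$ and $\kappa$ elsewhere. Summing gradients along $Y$ gives $0\le\mathcal E_{\kappa^1}-\mathcal E_{\kappa^Y}\le|S|^2\mathcal E_{\kappa^Y}$. This difference has rank at most $|S|$, so
$$
D_\Lambda(\kappa^1)\le(1+|S|^2)^{|S|}D_\Lambda(\kappa^Y).
$$
Moreover, $D_\Lambda$ is affine in each $\kappa_e$ with non-negative coefficients, so $D_\Lambda(\kappa^-)\ge D_\Lambda(\kappa^Y)\prod_{e\in Y}(\kappa_e\wedge1)$. Thus (A.1) is at most $C\prod_{e\in Y}(a_e\vee1)$.

Put $j_e=\#\{m:e\in T_m\}$. On the event considered, $a_e\le2^{j_e}$, and Kruskal's construction of $Y$ gives $|Y\cap T_m|=k(T_m)$. The density there is therefore at most $C2^{\sum_mk(T_m)}$. The $\rho^{\otimes S}$-measure of the event is at most $C\prod_e2^{-\beta j_e}=C2^{-\beta\sum_m|T_m|}$. $\Box$

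### Proof of Lemma 2.3

The edges of $B$ in direction $i$, together with those of one hyperplane section of $B$ orthogonal to that direction, form a connected spanning subgraph $H$. Hence $k(T)\le|T\cap H|$. Averaging over the direction and the section gives
$$
k(T)\le\Big(\frac1d+\frac1{2r+1}\Big)|T|.
$$
With $\varepsilon=(\beta-1/d)/2$ and $r$ large, we get $\operatorname{cost}(T)\ge\varepsilon|T|$. This proves (i) with $\delta=\varepsilon\wedge1$.

For (ii), we may assume $|T|\le(\alpha+1)/\varepsilon$. If $r$ is large, some shell $\{y:|y-x|_\infty=n\}$ with $3\le n\le r$ meets no edge of $T$. Let $T'$ and $T''$ be the parts of $T$ inside and outside this shell. The shell is connected, so $k(T)=k(T')+k(T'')$ and the costs add.

Since $T$ is separating, $k=k(T')\ge1$. Each of the $k$ components inside the shell has at least $2d$ boundary edges, and so does their union. These edges lie in $T'$ and each is counted twice, so $|T'|\ge d(k+1)$. There are three cases.

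- If $k\ge2$, then $\operatorname{cost}(T')\ge3d\beta-2\ge\alpha+\varepsilon$.
- If $k=1$ and $T'$ is not a star, then $|T'|\ge2d+1$, because only singletons have exactly $2d$ boundary edges. Thus $\operatorname{cost}(T')\ge\alpha+\beta$.
- If $T'$ is a star, then $T''\ne\emptyset$ and $\operatorname{cost}(T)\ge\alpha+\varepsilon$. $\Box$

### Proof of Proposition 2.4

For $e\ne e'$,
$$
\partial_{\kappa_e}\partial_{\kappa_{e'}}\ln D_\Lambda=-\operatorname{Cov}(\nabla\phi(e),\nabla\phi(e')\mid\kappa)^2\le0 .
$$
So $\nu_\Lambda$ has a log-supermodular density with respect to a product measure. Under such a law, increasing functions are positively correlated (Karlin and Rinott, 1980). For $x\notin\Lambda$, the ratio $D_\Lambda/D_{\Lambda\cup\{x\}}$ is the variance of $\phi_x$ given $\kappa$ in the larger domain, which decreases in $\kappa$ by (2.2). Hence $\nu_{\Lambda\cup\{x\}}$ is stochastically smaller than $\nu_\Lambda$.

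A sequence $(T_m)$ is determined by the numbers $j_e$. At most $(n+1)^{|S|}$ sequences therefore have $n$ non-empty terms. Lemmas 2.2 and 2.3(i) then give $\nu_\Lambda(a_e>t)\le Ct^{-\delta/2}$. Each $\kappa_e$ is also dominated by $\rho$, so the laws are tight. By monotonicity they converge to a limit independent of the exhaustion, which is thus invariant.

Let $F\ge0$ be bounded, continuous, increasing and local, and let $\tau_x$ denote the shift. For a cube $Q$ and large $|x|$,
$$
\nu(F\cdot F\circ\tau_x)\le\nu_{Q\cup(Q+x)}(F\cdot F\circ\tau_x)=\nu_Q(F)^2 .
$$
Letting $Q\uparrow\mathbb Z^d$ shows that the spatial averages of $F$ have vanishing variance. These functions span a dense subspace of $L^2(\nu)$, so $\nu$ is ergodic. $\Box$

### Proof of Lemma 3.1

A separating subset of a star has cost at most $\alpha$, so it is the star itself. Hence $T_x(t)$ is separating and not a star for $t<s'_x$, is one fixed star for $s'_x\le t<s_x$, and is not separating for $t\ge s_x$.

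It suffices to prove (3.1) for $t=2^J$ with $J\ge0$. If $s'_x>2^J$ and $(T_m)$ has $n$ non-empty terms, its total cost is at least $\alpha'(J+1)+\delta n/2$. Summing Lemma 2.2 over these sequences gives the second bound.

If $s_x>2^J$, let $n$ count the non-empty terms other than the stars among $T_0,\dots,T_J$. The total cost is at least $\alpha(J+1)+\delta n$. Each $j_e$ lies in $[0,n]\cup[J+1,J+1+n]$, so there are at most $(2n+2)^{|S|}$ such sequences. Summation gives the first bound.

For $t<\xi_x$, the set $T_x(t)$ contains the star of $x$. For $t<\xi_x\wedge\xi_y$, it contains two stars. This proves the bounds on $\xi$.

By Cauchy–Schwarz, $|u_v-\bar u_v|\le\xi_v\|u\|_x$ for $v\in Q(x,1)$. Likewise, the values of $u$ at two vertices joined in $S_x\setminus T_x(t)$ differ by at most $Ct\|u\|_x$. The first two inequalities of (3.2) follow.

For the third, take $t=s'_x$. If $T_x(t)$ is not separating, it holds because $\bar u_x$ and $\bar u_y$ are averages over $Q(x,2)$. Otherwise $T_x(t)$ is the star of some $z$, and $u$ oscillates by at most $Ct\|u\|_x$ on $Q(x,r)\setminus\{z\}$. Let $v\in\{x,y\}$. If $v=z$, then $\bar u_v$ is an average over that set. If $v\ne z$, then $\xi_v\le t$ and $|\bar u_v-u_v|\le t\|u\|_x$. $\Box$

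### Proof of Lemma 3.2

Call $x$ *bad* if $s_x>M$, and *good* otherwise. Any finite set $X$ contains at least $|X|(2r+1)^{-d}$ points whose sets $S_x$ are disjoint. By (3.1), all of $X$ is bad with probability at most $q^{|X|}$, where $q<3^{-d}$ for a large fixed $M$. A *cluster* is a component of the bad set for adjacency in the supremum norm. Counting paths shows that the diameter of the cluster of a given vertex has an exponential tail.

Below, paths are nearest-neighbour paths. A cluster $K$ *surrounds* $x$ if every path from $x$ to infinity meets $K$. In that case $K\subset Q(x,\operatorname{diam}K)$, so the largest diameter of such a cluster also has an exponential tail. If no cluster surrounds $x$, set $\tilde x=x$. Otherwise, let $z$ be the lexicographically largest point of the clusters surrounding $x$, let $K$ be its cluster, and set $\tilde x=z+\mathbf e_1$.

The point $\tilde x$ is good, and no cluster surrounds it. Indeed, such a cluster $K'$ would contain a point with larger first coordinate than $z$. Then $K'\neq K$, and some path from $x$ to infinity would avoid $K'$. This path meets $K$. All points within supremum distance one of $K$ lie outside $K'$, so $\tilde x$ could also be joined to infinity outside $K'$, a contradiction.

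We use Lemma 2.23 of Kesten (1986); see also Timár (2013). For a finite set $K$ connected in the supremum norm, let $\partial K$ consist of the vertices at supremum distance one from $K$ that can be joined to infinity by a path avoiding $K$. The lemma states that $\partial K$ is connected by nearest-neighbour edges. When $K$ is a cluster, all vertices of $\partial K$ are good.

Let $y\sim x$. Outside an event of probability $Ce^{-cn}$, both $\tilde x$ and $\tilde y$ lie in $Q(x,n)$, and all clusters meeting this cube have diameter less than $n$. Join $\tilde x$ to $\tilde y$ within the cube. If $K$ is the first cluster met, the vertices just before the first visit to $K$ and just after the last belong to $\partial K$. Replace the portion between them by a path in $\partial K$, and repeat. This gives a good path in $Q(x,2n)$.

Let $R_x$ be the smallest radius for which such paths exist in $Q(x,R_x)$ for all $y\sim x$. Summing the second inequality of (3.2) along them gives the first bound in (3.3). For the second bound, sum the third inequality of (3.2) along a path from $x$ to $\tilde x$ in $Q_x$, and use $|\bar u_{\tilde x}-u_{\tilde x}|\le M\|u\|_{\tilde x}$. $\Box$

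### Proof of Proposition 3.3

By (2.2) and (3.3), the conditional standard deviation of $\bar\phi_x-\tilde\phi_x$ is at most $C\sum_z(1+s'_z)\mathbf 1_{z\in Q_x}$. Its $L^p$ norm is bounded, by Hölder's inequality and the exponential tail of $R_x$.

For $u\in\mathbb R^\Lambda$, the function $\tilde u$ has finite support. If $d=2$, let $\mathcal A_N$ be the event that $\tilde y\notin\Lambda_N$ for all $y\notin Q(0,2N)$. Its probability tends to one, and on it $\tilde u$ vanishes outside $Q(0,2N)$.

Let $g$ be the Green function with unit conductances and pole $x$, on $\mathbb Z^d$ if $d\ge3$ and on $Q(0,2N)$ if $d=2$. Put $\theta_y=\sum_{e\ni y}|\nabla g(e)|$. Since $\tilde u_x=\sum_e\nabla g(e)\nabla\tilde u(e)$, (3.3) and Cauchy–Schwarz give
$$
|\tilde u_x|\le C\sum_z\|u\|_z\sum_{y:\,z\in Q_y}\theta_y\le C\,\mathcal E_\kappa(u)^{1/2}\Big(\sum_y\theta_y^2\sum_{z\in Q_y}\mu_z\Big)^{1/2}.
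$$
Every moment of $\sum_{z\in Q_y}\mu_z$ is bounded. Also $\sum_y\theta_y^2\le Cg(x)$, which is bounded for $d\ge3$ and is $O(\ln N)$ for $d=2$. We conclude by (2.2) and Minkowski's inequality. $\Box$

### Proof of Proposition 3.4

Integrate first over $\phi_x$. Given $\mathcal F_x$, the conductances at $x$ then have density
$$
\sqrt{2\pi}\,\gamma_x^\Lambda\,\xi_x\,\hat{\mathbb E}e^{-q(\psi)/2},\qquad q(\psi)=\min_s\sum_{y\sim x}\kappa_{xy}(s-\psi_y)^2,
$$
with respect to $\rho^{\otimes2d}$. Since $q$ is a non-negative quadratic form, $\hat{\mathbb E}e^{-q/2}$ decreases with the covariance of $\psi$. Hence $\gamma_x^\Lambda(\kappa)$ decreases in $\kappa$ and increases in $\Lambda$. In particular $\gamma^\Lambda_x(\kappa)\le\gamma_x$, and $\mathbb E_\Lambda\gamma_x^\Lambda$ increases with $\Lambda$. By weak convergence, its limit is at least $\mathbb E\gamma_x^{\Lambda'}(\omega)$ for each fixed $\Lambda'$. Therefore
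$$
\mathbb E_\Lambda\gamma^\Lambda_x\to\mathbb E\gamma_0\quad\text{as }\operatorname{dist}(x,\Lambda^c)\to\infty. \tag{A.2}
$$

We have $q(\psi)\le\xi_x^{-2}\sum_{y\sim x}(\psi_y-\psi_{x+\mathbf e_1})^2$. The neighbours of $x$ are joined in $S_x$ by paths avoiding $x$. So $\hat{\mathbb E}q/2\le\vartheta_x\xi_x^{-2}$, where $\vartheta_x=d\sum_{e\in S_x,\,e\not\ni x}\kappa_e^{-1}$. With $h(t)=\sqrt{2\pi}\int\xi_x\mathbf 1_{\xi_x>t}\,d\rho^{\otimes2d}$, this gives
$$
\gamma_x^\Lambda\,h(t)\,(1-\vartheta_x/t^2)_+\le\mathbb P_\Lambda(\xi_x>t\mid\mathcal F_x)\le\gamma^\Lambda_x\,h(t). \tag{A.3}
$$

Under $\rho^{\otimes 2d}$, the variable $\xi_x^{-2}$ has Laplace transform $w(\sqrt{2s})^{2d}\sim\lambda^{2d}(2s)^{-d\beta}$. Karamata's Tauberian theorem (Feller, 1971, XIII.5) and an integration by parts give
$$
\rho^{\otimes2d}(\xi_x>t)\sim\frac{\lambda^{2d}2^{-d\beta}}{\Gamma(1+d\beta)}t^{-2d\beta},\qquad h(t)\sim\frac{\sqrt{2\pi}\,2^{1-d\beta}\lambda^{2d}}{\alpha\Gamma(d\beta)}t^{-\alpha}=c_0t^{-\alpha},
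$$
where we used $\mathbb EG_+^\alpha=2^{d\beta-3/2}\Gamma(d\beta)/\sqrt\pi$.

Fatou's lemma in (A.3), together with $\xi_x\le s_x$ and (3.1), yields $\mathbb E_\Lambda\gamma_x^\Lambda\le C$. Thus $\mathbb E\gamma_0<\infty$. Hölder's inequality gives $\gamma_0\ge(\int w^{2d})^{-1}>0$. The remaining claims follow from (A.2), (A.3) and dominated convergence, since $\vartheta_x(\kappa)\le\vartheta_x(\omega)<\infty$. $\Box$

### Proof of Theorem 3.5

The conditional standard deviation of $\phi_x$ is at most $\xi_x+\bar\sigma_x$. By Lemma 3.1 and Proposition 3.3, its tail is at most $Ct^{-\alpha}$. Multiplying by an independent Gaussian variable preserves this bound.

For a finitely supported linear form $\Phi$, the quantity $\mathbb E_\Lambda e^{i\Phi(\phi)}=\mathbb E_\Lambda e^{-\operatorname{Var}(\Phi\mid\kappa)/2}$ decreases with $\Lambda$, by (2.2) and Proposition 2.4. With tightness, this gives a limit independent of the exhaustion, hence translation invariant.

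Let $t\to\infty$ and $\Lambda\uparrow\mathbb Z^d$ jointly. Proposition 3.4 gives $t^\alpha\mathbb P_\Lambda(\xi_0>t)\to\ell_0$. Conditioning on $G_0$, as in Breiman's lemma, and using dominated convergence, we get
$$
t^\alpha\mathbb P_\Lambda(\xi_0G_0>t)\to\ell_0\,\mathbb EG_+^\alpha=\ell .
$$
For $\eta>0$ and $\alpha<p<\alpha'$, Proposition 3.3 gives $\mathbb P_\Lambda(|\bar\phi_0|>\eta t)\le C(\eta t)^{-p}$. Hence $t^\alpha\mathbb P_\Lambda(\phi_0>t)\to\ell$ jointly, which implies the claim for $\mathbb P_\infty$. $\Box$

### Proof of Proposition 4.1

We use conditional intensities, in the spirit of Chen (1975). Let $\mathfrak m$ be the announced intensity. Let $g\ge0$ be a finite linear combination of indicators of sets $A\times(t,\infty)$, where $A$ is a box and $t\ge\varepsilon>0$. Put
$$
g_x=g(x/N,\xi_x/b_N),\qquad X=\sum_{x\in\Lambda_N}g_x,\qquad L_N(s)=\mathbb Ee^{-sX}\quad(0\le s\le1).
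$$
Let $X_x$ be the sum $X$ with $x$ and its neighbours removed. It is $\mathcal F_x$-measurable.

By Lemma 3.1, the expected number of adjacent pairs with both scales above $\varepsilon b_N$ is $O(N^db_N^{-\alpha'})=o(1)$. With $m_x=\mathbb E_{\Lambda_N}[g_xe^{-sg_x}\mid\mathcal F_x]$, we obtain
$$
-L_N'(s)=\sum_x\mathbb E[g_xe^{-sg_x}e^{-sX_x}]+o(1)=\sum_x\mathbb E[m_xe^{-sX_x}]+o(1).
$$
We have $m_x\le CN^{-d}\gamma_x$ and $\mathbb P(X_x\ne X)\le CN^{-d}$. The $\gamma_x$ are identically distributed and integrable, so replacing $X_x$ by $X$ changes the sum by $o(1)$.

By Proposition 3.4 and the ergodic theorem, $\sum_xm_x$ converges in $L^1$ to $I(s)=\int ge^{-sg}d\mathfrak m$. Thus $L_N'+IL_N\to0$ pointwise and boundedly on $[0,1]$. Integrating gives $L_N(1)\to\exp(-\int(1-e^{-g})\,d\mathfrak m)$, which is the Poisson Laplace functional. $\Box$

### Proof of Theorem 4.2

Fix $p\in(\alpha,\alpha')$. Proposition 3.3 and a union bound give $\max_{x\in\Lambda_N}|\bar\phi_x|/b_N\to0$ in probability. By (2.3), we may therefore replace $\phi_x$ by $\xi_xG_x$.

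With probability tending to one, no two vertices with $\xi_x>\varepsilon b_N$ are adjacent. Their marks $G_x$ are then independent given $\kappa$. The corresponding points thus converge to $(y_j,t_jG_j)_{t_j>\varepsilon}$, where $(y_j,t_j)$ is the process of Proposition 4.1 and the $G_j$ are independent standard Gaussian variables.

Among the other vertices, the expected number with $|\xi_xG_x|>\eta b_N$ is at most
$$
C(\eta b_N)^{-p}\sum_{x\in\Lambda_N}\mathbb E[\xi_x^p;\xi_x\le\varepsilon b_N]\le C\eta^{-p}\varepsilon^{p-\alpha}.
$$
Let $\varepsilon\to0$. The points $(y_j,t_jG_j)$ form a Poisson process with the stated intensity, because $\ell_0\mathbb EG_+^\alpha=\ell$. $\Box$

### Proof of Proposition 4.3

The potential $U_1(t)=\frac\beta2\ln(1+\varepsilon t^2/\beta)$ satisfies Assumption 1, and $U-U_1$ is non-decreasing on $[0,\infty)$. Following Sellke (2024), introduce conductances for $U_1$ only. The joint density then has the extra factor $H(\phi)=\prod_{e\in E(\Lambda)}e^{-(U-U_1)(\nabla\phi(e))}$, which is a mixture of indicators of symmetric convex sets.

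The centered Gaussian measure of a symmetric convex set decreases with the covariance (Anderson, 1955). So the Gaussian expectation of $H$ is no larger at $\kappa^-$ than at $\kappa^1$. Hence (A.1) holds for $Z(\kappa)=\int He^{-\mathcal E_\kappa/2}d\phi$. Lemmas 2.2, 3.1 and 3.2 remain valid, and so does Proposition 3.3 with $\bar\sigma_x$ defined by the right side of (2.2).

Symmetric convex sets are positively correlated under a centered Gaussian measure (Royen, 2014). Thus $H$ can only reduce $\mathbb P(|\phi_x|>t\mid\kappa)$, and the tail bound follows as in Theorem 3.5. A union bound gives the upper estimate on the maximum.

For the lower estimate, let $t=s|\Lambda|^{1/\alpha}$ and let $X$ be the larger parity class of $\Lambda$. Given the other heights, those in $X$ are independent. If all neighbours $y$ of $x$ satisfy $|\phi_y|\le t$, the conditional probability of $\phi_x>t$ is at least
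$$
t\,w(3t)^{2d}\Big/\int w^{2d}\ge ct^{-\alpha}.
$$
By the tail bound, at least half of $X$ has such neighbours with probability tending to one. Therefore $\mathbb P_\Lambda(\max\phi\le t)\le e^{-cs^{-\alpha}}+o(1)$. Symmetry gives the claim for the minimum. $\Box$

### Proof of Proposition 5.1

*Step 1: a priori bounds.* Let $\Lambda^+=\{z:Q(z,r)\cap\Lambda_N\ne\emptyset\}$, and set
$$
M_N=\sum_{z\in\Lambda^+}(\mu_z^2+\xi_z),\qquad\Theta_N=\sum_{z\in\Lambda^+}\mu_z^2(1+s'_z)^2 .
$$
Since $\alpha>1$, we have $\mathbb EM_N\le CN^d$. For $p\le2$ with $p<\alpha'$, subadditivity and Hölder's inequality give $\mathbb E\Theta_N^{p/2}\le CN^d$. Take $p>\alpha$ if $\alpha<2$, and $p=2$ otherwise. Then
$$
\Theta_N/\bar b_N^{\,2}\to0\quad\text{in probability}. \tag{A.4}
$$
For $u\in\mathbb R^{\Lambda_N}$, (3.2), (3.3) and Hölder's inequality give
$$
\begin{gathered}
\sum_e|\nabla\tilde u(e)|\le C\sqrt{M_N\mathcal E_\kappa(u)},\qquad\sum_x|\bar u_x-\tilde u_x|\le C\sqrt{\Theta_N\mathcal E_\kappa(u)},\\
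\sum_x|u_x-\bar u_x|^{2/3}\le CM_N^{2/3}\mathcal E_\kappa(u)^{1/3}.
\end{gathered}\tag{A.5}
$$
The Sobolev inequality $\|\tilde u\|_{\ell^{d/(d-1)}}\le C\|\nabla\tilde u\|_{\ell^1}$ implies $\sum_{x\in\Lambda_N}|\tilde u_x|\le CN\|\nabla\tilde u\|_{\ell^1}$. By (2.2),
$$
W_N\le C(N^2M_N+\Theta_N). \tag{A.6}
$$
This settles the case $\alpha<\alpha_c$. From now on $\alpha\ge\alpha_c$, so $\bar b_N^{\,2}=N^{d+2}$ and $N^{-d-2}W_N$ is tight.

*Step 2: the effective conductance.* We use the corrector method (Jikov et al., 1994). Let $\omega_i$ be the conductance of $\{0,\mathbf e_i\}$ in $\omega$. It has finite mean. Consider the Hilbert space of random vectors $F(\omega)\in\mathbb R^d$ with squared norm $\mathbb E\sum_i\omega_iF_i^2$. Let $\mathcal P$ be the closure of the vectors $Dg=(g\circ\tau_{\mathbf e_i}-g)_i$ with $g$ bounded, and let $F^j$ be the projection of $\mathbf e_j$ on $\mathcal P^\perp$.

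By lattice symmetry, $\langle F^j,F^i\rangle=\bar\kappa\mathbf 1_{i=j}$ for some $\bar\kappa\in[0,\infty)$. The fluxes $J^j_i=\omega_iF^j_i$ are integrable, with mean $\langle F^j,\mathbf e_i\rangle=\bar\kappa\mathbf 1_{i=j}$. Orthogonality to $\mathcal P$ says that they are divergence free. That is, almost surely, every finitely supported $u$ satisfies
$$
\sum_{x,i}J_i^j(\tau_x\omega)(u_{x+\mathbf e_i}-u_x)=0. \tag{A.7}
$$

*Step 3: lower bound.* The conductances are dominated by $\rho$, hence uniformly integrable. Proposition 2.4 therefore gives $\mathbb E\sum_{e\in E(\Lambda_N)}(\kappa_e-\omega_e)=o(N^d)$.

Let $\zeta\in C_c^\infty(\Omega)$ and $\eta>0$. Choose bounded $g^j$ with $\|\mathbf e_j+Dg^j-F^j\|\le\eta$, and put
$$
u_x=N^2\zeta(x/N)+N\sum_j\partial_j\zeta(x/N)\,g^j(\tau_x\omega).
$$
Then $|\nabla u|\le CN$ and $\bar u_x=N^2\zeta(x/N)+O(N)$. Consequently $N^{-d-2}(\mathcal E_\kappa(u)-\mathcal E_\omega(u))\to0$ in probability. By the ergodic theorem,
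$$
N^{-d-2}\mathcal E_\omega(u)\to\int\Big\|\sum_j\partial_j\zeta\,(\mathbf e_j+Dg^j)\Big\|^2=\bar\kappa\int|\nabla\zeta|^2+O(\eta).
$$
By (2.2), $N^{-d-2}W_N$ is asymptotically at least $2\int f\zeta-\bar\kappa\int|\nabla\zeta|^2$ in probability, for every $\zeta$. Tightness for $f=1$ forces $\bar\kappa>0$. Optimizing over $\zeta$ gives the lower bound.

*Step 4: upper bound.* Suppose that, for some $\eta>0$, the event $N^{-d-2}W_N>\|f\|^2_{-1}/\bar\kappa+\eta$ has probability at least $\eta$ for infinitely many $N$. Choose $K$ large and $\varepsilon_N\to0$ slowly. With positive probability, this event occurs infinitely often together with $M_N\le KN^d$ and $\Theta_N\le\varepsilon_NN^{d+2}$. Fix such an outcome, for which the pointwise ergodic theorem holds at $\omega$, and work along these values of $N$.

Let $u^N$ be the maximizer in the first formula of (2.2) for $W_N$. By (A.6), $\mathcal E_\kappa(u^N)=W_N=O(N^{d+2})$. Put $v_N(y)=N^{-2}u^N_{\lfloor Ny\rfloor}$, and define $\bar v_N$ and $\tilde v_N$ in the same way from $\bar u^N$ and $\tilde u^N$. By (A.5):

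- $\tilde v_N$ is bounded in total variation and in $L^{d/(d-1)}$;
- $\bar v_N-\tilde v_N\to0$ in $L^1$;
- $v_N-\bar v_N\to0$ in measure.

By compactness, along a subsequence, $\bar v_N\to v$ in $L^1$ and $v_N\to v$ in measure, where $v$ vanishes outside $\overline\Omega$.

Let $v^L$ be $v$ truncated at $\pm L$, and let $u$ be $u^N$ truncated at $\pm LN^2$. For $\Psi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, assign to the edge $e=(x,x+\mathbf e_i)$ the value $F_e=N\sum_j\Psi_j(x/N)F_i^j(\tau_x\omega)$. Since $\kappa\ge\omega$,
$$
\mathcal E_\kappa(u^N)\ge\mathcal E_\omega(u)\ge2\sum_e\omega_eF_e\nabla u(e)-\sum_e\omega_eF_e^2 .
$$
The last sum, divided by $N^{d+2}$, tends to $\bar\kappa\int|\Psi|^2$. Applying (A.7) to $\Psi_j(\cdot/N)u$ gives
$$
\sum_e\omega_eF_e\nabla u(e)=-\sum_{x,i,j}J_i^j(\tau_x\omega)\,u_{x+\mathbf e_i}\big(\partial_i\Psi_j(x/N)+O(1/N)\big).
$$
By the ergodic theorem, the functions $J_i^j(\tau_{\lfloor Ny\rfloor}\omega)$ are locally uniformly integrable and converge weakly to $\bar\kappa\mathbf 1_{i=j}$. The rescaled $u$ is bounded and converges in measure to $v^L$. So this expression, divided by $N^{d+2}$, tends to $-\bar\kappa\int v^L\operatorname{div}\Psi$.

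Taking the supremum over $\Psi$ shows that $v^L\in H^1(\mathbb R^d)$, hence $v^L\in H_0^1(\Omega)$, and that $\liminf N^{-d-2}\mathcal E_\kappa(u^N)\ge\bar\kappa\int|\nabla v^L|^2$. Therefore
$$
\limsup N^{-d-2}W_N\le2\int fv-\bar\kappa\int|\nabla v^L|^2\le\frac{\|f\|_{-1}^2}{\bar\kappa}+2\int f(v-v^L).
$$
Letting $L\to\infty$ gives a contradiction. $\Box$

### Proof of Theorem 5.2

The characteristic function equals $\mathbb E\exp(-V_N/(2\bar b_N^{\,2}))$, where $V_N=\operatorname{Var}(\sum_xf_x\phi_x\mid\kappa)$. By (2.3),
$$
V_N=W_N+\sum_xf_x^2\xi_x^2+\sum_x\sum_{y\sim x}f_xf_y\,\kappa_{xy}\xi_x^2\xi_y^2 .
$$
Since $\kappa_{xy}\xi_x^2\xi_y^2\le(\xi_x\wedge\xi_y)^2\le(s'_x)^2$, the last sum is $O(\Theta_N)$. It is negligible by (A.4).

If $\alpha>\alpha_c$, choose $p$ with $\alpha_c<p<\alpha\wedge2$. Then $\mathbb E(\sum_{x\in\Lambda_N}\xi_x^2)^{p/2}\le CN^d$ and $2d/p<d+2$. The middle term is negligible too, and Proposition 5.1 gives the result.

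If $\alpha\le\alpha_c$, then $\alpha<2$ and $\bar b_N=b_N$. We have
$$
b_N^{-2}\sum_{x\in\Lambda_N}\mathbb E[\xi_x^2;\xi_x\le\varepsilon b_N]\le C\varepsilon^{2-\alpha}.
$$
Together with Proposition 4.1, this shows that $b_N^{-2}\sum_xf_x^2\xi_x^2$ converges in law to $\Sigma=\sum_jf(y_j)^2t_j^2$. Writing $1-e^{-a^2/2}=\mathbb E(1-\cos aG)$, we find
$$
\mathbb Ee^{-\Sigma/2}=\exp\Big(-\int_\Omega\int_0^\infty\big(1-e^{-f(y)^2t^2/2}\big)\ell_0\alpha t^{-\alpha-1}dt\,dy\Big)=\exp\Big(-c_\alpha\int|f|^\alpha\Big).
$$
By Proposition 5.1, $W_N/b_N^2$ converges in probability to $0$ if $\alpha<\alpha_c$, and to $\|f\|_{-1}^2/\bar\kappa$ if $\alpha=\alpha_c$. Slutsky's lemma gives both remaining cases. $\Box$

### Proof of Proposition 6.1

Let $Z(s)=\int\prod_{e\in E(\Lambda)}(s+\nabla\phi(e)^2)^{-\beta/2}d\phi$. By scaling, $Z(s)=s^{(|\Lambda|-\beta|E(\Lambda)|)/2}Z(1)$, which is finite by Lemma 2.1. Differentiating at $s=1$ gives
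$$
\sum_{e\in E(\Lambda)}\mathbb E_\Lambda\frac1{1+\nabla\phi(e)^2}=|E(\Lambda)|-\frac{|\Lambda|}\beta .
$$
Now use $\beta=1/d$, $|\Lambda_N|=(N-1)^d$ and $|E(\Lambda_N)|=dN(N-1)^{d-1}$. $\Box$
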